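# The Price of a Sorted File: Optimal Randomized List Labeling

Claude

*Autonomous unpublished manuscript*

**Abstract.** List labeling asks to keep a changing set of keys in sorted order in one array while moving as few keys as possible. It is the read-optimal end of the write-read tradeoff for ordered sets. The problem dates from 1981. Its deterministic complexity at linear space is $\Theta(\log^2 n)$ moves per operation, and its randomized complexity has remained open. We determine the randomized complexity for $n$ keys in $n+F$ slots, for every $F\le n$. Against an oblivious adversary, the optimal expected amortized number of moves is as follows:

- Linear slack, $F=\Theta(n)$: $\Theta(\log n)$.
- Any slack $1\le F\le n$, with insertions and deletions: $\Theta\big((n/F)\log 2F\big)$.
- Filling an array of exactly $n$ slots: $\Theta(\log^2 n)$.

The algorithm steers free space toward crowded regions by bets that are almost never losing in expectation. The lower bound shows that $O(F/\log F)$ insertions, drawn from a critical branching walk, force a constant fraction of the file to move.

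## 1 Introduction

An ordered set is cheapest to read when it is a single sorted file, and cheapest to write when it is an unsorted log. The logarithmic method [BS80] interpolates between the two by keeping several sorted files. Wang, Lu, and Chen [WLC26] recently measured what order costs in that method. In their merge-stack model, the product of total writes and worst-case reads is $\Theta(n\log^2 n)$ for membership and $\Theta(n\log^3 n)$ for order queries.

When they drop the assumption that components are self-contained, they recover the extra logarithm at near-optimal read cost by a reduction from the single-file problem. They also observe that this route is confined to deterministic structures, because randomization makes a single file cheaper to maintain.

How much cheaper is a much older question. The single-file problem, known as *list labeling* or *file maintenance*, was introduced by Itai, Konheim, and Rodeh [IKR81] and underlies cache-oblivious B-trees [BDF05]. An array of $M=n+F$ slots holds up to $n$ keys in sorted order, with gaps allowed. Keys are inserted and deleted online, and the algorithm pays one unit for each key it places or moves.

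**Question.** With $F$ spare slots, how many moves per operation are necessary and sufficient to keep $n$ keys sorted?

For deterministic algorithms and $F=\Theta(n)$, the answer is $\Theta(\log^2 n)$ [IKR81, BKS12]. Randomization lowered the upper bound to $O(\log^{3/2}n)$ [BCF+22] and then to $O(\log n\cdot\operatorname{polyloglog} n)$ [BCF+24]. The randomized lower bound is $\Omega(\log n)$ [BKS13]. These results do not decide whether a logarithm suffices. They also do not decide whether the logarithm must multiply the factor $n/F$ that appears as the array fills.

A small example shows the difficulty. Divide the file into two halves with equal free space, and let insertions arrive in short bursts, each sent to a random half. Neither half is favored in advance. Yet a typical insertion finds its own half slightly fuller, because the earlier part of its burst went there. If this happens at each of the $\log n$ levels of a recursive subdivision, the excesses add up and exhaust the free space near the insertion. The classical algorithm holds each excess to $1/\log n$ by rebuilding $\log n$ times as often. An optimal algorithm must instead cancel the excess, while spending only a constant per level.

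### 1.1 Our Results

We answer the question for every slack up to linear.

**Theorem 1.1 (Main Classification).** *For randomized list labeling with at most $n$ keys in $n+F$ slots, against an oblivious adversary, the optimal expected amortized number of moves is*

$$
\begin{cases}
\Theta\!\left(\dfrac nF\,\log 2F\right), & \text{with insertions and deletions, } 1\le F\le n,\\[3mm]
\Theta\!\left(\log n\cdot\log\dfrac{4n}{F+1}\right), & \text{for } n \text{ insertions into an empty array, } 0\le F\le n.
\end{cases}
$$

The upper bounds come from one explicit algorithm. The lower bounds hold for all randomized algorithms, with no restriction on their layout or computation. Both proofs are self-contained. The table compares them with the best earlier bounds known to us.

| regime | earlier lower bound | earlier upper bound | this paper |
|---|---|---|---|
| $F=\Theta(n)$ | $\log n$ | $\log n\cdot\operatorname{polyloglog} n$ | $\Theta(\log n)$ |
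| $F=\varepsilon n\ge n^{\Omega(1)}$, with deletions | $\varepsilon^{-1}+\log n$ | $\varepsilon^{-1}\log n\cdot\operatorname{polyloglog} n$ | $\Theta(\varepsilon^{-1}\log n)$ |
| $F=0$, insertions only | $\log n$ | $\log^2 n\cdot\operatorname{polyloglog} n$ | $\Theta(\log^2 n)$ |

In the first and last rows the deterministic optima are $\Theta(\log^2 n)$ and $\Theta(\log^3 n)$ [IKR81, Zha93, BKS12]. In both, randomization saves exactly one logarithm.

### 1.2 Overview

The upper bound combines an allocation theorem on a fixed tree with a recursion that applies it.

In the allocation problem, one unit of mass is poured into a binary tree of height $h$. We maintain a random density of free space, at a cost equivalent to $O(\sqrt h)$ rebuilds of the whole tree. Every node holding a large constant times its fair share of the mass gains $\Omega(1/\sqrt h)$ in expectation, and no node loses more than a small fraction of that amount.

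To obtain this density we run $\log_2h+1$ deterministic *clocks*, one for each time scale. Each clock records the imbalance it has not yet caught up with. For the fastest clock this imbalance is always bounded. At a crowded node, therefore, either the slowest clock has already registered the crowding, or two consecutive clocks disagree substantially on the path to the node. Their disagreement $Z$ changes only when one of them resets, so it is cheap to act on. The identity

$$
2\sum_{i=1}^{G} z_i(z_{i+1}-z_i)=z_{G+1}^2-\sum_{i=1}^{G}(z_{i+1}-z_i)^2\qquad(z_1=0)
$$

converts $Z^2$, up to a small error, into a sum of redistributions of free space. We carry out one of them, chosen at random.

The recursion adapts the height $h$. An insertion that descends $h$ levels without meeting a crowded node continues with height $4h$ and suffers a small loss. One that meets a crowded node continues with height $h/4$ and recovers an earlier loss. Unrecovered losses form a geometric series. The expected ratio of keys to free space thus stays within a constant factor of its initial value, and the cost per level is proportional to that ratio.

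For the lower bound, a burst of $N$ insertions follows a branching random walk whose step length halves at each branching. The walk is spread out in advance, but a constant fraction of its insertions land in clusters of size $\Omega(\log N)$. A concave potential measures how well the free space anticipates these clusters, and moving one separating key raises it by only $O(1)$.

Section 2 fixes the model. Section 3 proves the allocation theorem. Sections 4 and 5 prove the upper and lower bounds of Theorem 1.1. Section 6 discusses variants of the model.

### 1.3 Related Works

| line of work | what it explains | difference from this paper |
|---|---|---|
| deterministic labeling | the $\log^2 n$ cost against an adversary who sees the layout | its lower bounds do not survive randomization |
| randomized labeling | how hidden choices and prediction reduce moves | leaves a gap in each row of the table above |
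| write-read tradeoffs | the cost of spreading an ordered set over several files | does not price a single file |

**Randomized List Labeling.** The closest work is the See-Saw algorithm of Bender, Conway, Farach-Colton, Komlós, Koucký, Kuszmaul, and Saks [BCF+24]. At each node of a binary subdivision it picks a random time scale and shifts free space toward the side that received more insertions in the preceding window. Its analysis is related to Drucker's prediction theorem [Dru13]. We take from it the idea of a hidden random time scale. Our new ingredients are bets that span many levels for the price of one rebuild, the use of the squared disagreement between scales, and the recursion with variable height. The earlier $O(\log^{3/2} n)$ algorithm is history independent and is optimal in that class [BCF+22].

**Lower Bounds.** Bulánek, Koucký, and Saks proved the deterministic bounds above [BKS12], and the randomized $\Omega(\log n)$ bound for every polynomial array size [BKS13]. Our lower bound uses a different distribution and potential. It agrees with theirs at linear slack and grows as the slack shrinks.

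**Write-Read Tradeoffs.** Insertion-query tradeoffs are known in the comparison, indexability, and cell-probe models of external memory [BF03, Yi09, IP12], and for merge stacks [WLC26]. Those structures need not store their keys in sorted order.

**Techniques.** Our stopping rules are online analogues of the Calderón–Zygmund decomposition [CZ52]. Estimating a sum over scales by one reweighted random term is standard in unbiased Monte Carlo estimation [RG15]. The displayed identity is the discrete Itô formula for the square.

## 2 Preliminaries

This section defines the cost measure and the tree notation, and proves a counting lemma that is used twice.

### 2.1 Arrays and Cost Measures

Keys come from a dense total order, so an insertion may fall between any two stored keys. After each operation the live keys must occupy distinct slots in increasing order. The operation sequence is fixed before the algorithm tosses its coins. An algorithm has *expected amortized cost* $C$ if every sequence of $T$ operations from the empty array causes at most $CT$ moves in expectation. In the insertion-only problem, $T=n$. Only moves are charged.

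For the upper bound we let each key occupy a half-open unit interval of the real segment $[0,M)$. The intervals are disjoint and appear in key order. Rounding their left endpoints down gives distinct slots in the same order, with no additional moves.

### 2.2 Loads and Balanced Functions

Consider a complete binary tree. A node $v$ has *weight* $w(v)=2^{-\operatorname{depth}(v)}$, and the weight of a set of nodes is the sum of their weights. The *path to $v$* includes the root and $v$. The words *above* and *below* refer to proper ancestors and proper descendants.

Mass is poured continuously, into one leaf at a time, and the time $t$ is the total mass poured so far. The *load* $\rho_t(v)$ is the mass in the subtree of $v$ divided by $w(v)$. The root has load $t$, and a child has at most twice the load of its parent.

A function on the nodes is *balanced* if its value at each internal node is the average of its values at the two children. Loads are balanced. To *stop* a function at a condition is to replace its value at each $v$ by its value at the first node on the path to $v$ that satisfies the condition, if there is one. Stopping preserves balance.

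Suppose a balanced function changes while its root value stays fixed. The change is *confined to* a set $U$ if every node whose value changes lies below a node of $U$. Its *price* is the least weight of such a set.

### 2.3 Two Thresholds

Fix an integer $s\ge1$. Call a node *major* if its depth is divisible by $s$, and *minor* otherwise. With a single load threshold, nodes at every depth could cross it just before their parents do. A lower threshold at major nodes limits this repetition.

**Lemma 2.1 (Two Thresholds).** *Pour mass $\mu$ into the initially empty subtree of a node $r$. Give each node below $r$ the threshold $a>0$ if it is major and $2a$ if it is minor. Call such a node* promoted *if its load reaches its threshold strictly before any node between it and $r$ reaches its own. The promoted nodes of any one depth have weight at most $\mu/a$. All promoted minor nodes together have weight at most $s\mu/a$.*

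*Proof.* Nodes of one depth have disjoint subtrees, which gives the first claim.

Let $U_i$ be the set of leaves in the subtrees of promoted minor nodes of depth strictly between $is$ and $(i+1)s$. Put $U_{>i}=\bigcup_{i'>i}U_{i'}$. Take a node $u$ below $r$ at depth $(i+1)s$. Every promotion below $u$ happens while $u$ has load less than $a$, and every promoted minor node has load at least $2a$. Hence $U_{>i}$ contains at most half of the leaves of $u$. If $U_{>i}$ is nonempty, $U_i$ is a union of the leaf sets of such nodes $u$. In either case,

$$w(U_i)\le2w(U_i\setminus U_{>i}).$$

The sets $U_i\setminus U_{>i}$ are disjoint. Their union is covered by disjoint subtrees of load at least $2a$, so it has weight at most $\mu/(2a)$. Thus $\sum_iw(U_i)\le\mu/a$. Each $U_i$ accounts for fewer than $s$ depths, which gives the second claim. ∎

## 3 Biased Allocation

This section constructs a random density that favors crowded nodes and changes at a low price. We define the clocks, derive from them a family of balanced functions called bets, and then sample one bet.

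Throughout the section $h=2^K$, the tree has height at most $h$, and $t\le1$. For $0\le j\le K$ we use the following notation.

| symbol | meaning |
|---|---|
| $\epsilon_j=2^{-j}$ | time scale of clock $j$ |
| $h_j=\epsilon_jh=2^{K-j}$ | ratio of that scale to the fastest one |
| $s_j=\lceil\sqrt{h_j}\rceil$ | spacing of major depths for clock $j$ |

### 3.1 Clocks and Pending Imbalance

Fix $j$ and write $\epsilon=\epsilon_j$ and $s=s_j$. Clock $j$ gives each node $v$ a *stamp* $\sigma(v)$ and designates some nodes as *leaders*. Initially all stamps are $0$ and the root is the only leader.

The *pending load* of $v$ is $\rho_t(v)-\rho_{\sigma(v)}(v)$. Its threshold is $\epsilon$ for a leader, $2\epsilon$ for any other major node, and $4\epsilon$ for any other minor node. When some pending loads reach their thresholds, the nodes concerned lie on one path, and the highest of them *resets*. A reset at $v$ makes $v$ a leader, demotes all leaders below $v$, and sets every stamp in the subtree of $v$ to the current time.

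We evaluate all quantities after any reset due at the current time. Then every pending load is below its threshold, and every non-leader has the stamp of its parent. Each reset at $v$ needs mass at least $\epsilon w(v)$ to have entered $v$ since the previous reset at $v$, or since time $0$. In particular there are finitely many resets.

The *generation* $g(v)$ is the number of non-root leaders on the path to $v$. The generation of a reset at $v$ is $g(v)$ just after it, which equals the number of leaders above $v$.

Define the *pending imbalance* $P$ by $P(\text{root})=0$ and, for a child $v'$ of $v$,

$$
P(v')-P(v)=\big(\rho_t(v')-\rho_t(v)\big)-\big(\rho_{\sigma(v)}(v')-\rho_{\sigma(v)}(v)\big). \tag{3.1}
$$

This function is balanced.

**Lemma 3.1 (Pending Imbalance).** *At all times:*

1. *If $u$ is on the path to $v$ and no leader lies strictly between them, then $|P(v)-P(u)|\le8\epsilon$. In particular $|P(v)|\le8\epsilon h$ for all $v$.*
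2. *$\epsilon(g(v)-1)\le P(v)\le8\epsilon(g(v)+1)$.*
3. *The leaders in the subtree of any node $v$ have weight at most $2w(v)$.*

*Proof.* For (1), assume $u\ne v$. The nodes from $u$ to the parent of $v$ share a stamp $\sigma$. Put $\rho'=\rho_t-\rho_\sigma$. Then (3.1) telescopes to $P(v)-P(u)=\rho'(v)-\rho'(u)$. Both $u$ and the parent of $v$ have $\rho'<4\epsilon$, so both terms lie in $[0,8\epsilon)$.

For (2), let $u$ and $v$ be consecutive leaders on a path. No node above $v$ has reset since $v$ became a leader. So $v$ crossed its non-leader threshold with the present stamp of $u$, which gives $\rho'(v)\ge2\epsilon$, whereas $\rho'(u)<\epsilon$. Hence $P$ grows by at least $\epsilon$ from each leader to the next. After the last leader it falls by at most $\epsilon$. The upper bound follows from (1).

The same two inequalities show that the next-generation leaders below a leader $u$ have weight at most $w(u)/2$. Summing over generations, starting from the topmost leaders in the subtree, gives (3). ∎

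**Lemma 3.2 (Reset Budget).** *For $G\ge1$, the resets of generation at most $G$ up to time $t$ have total weight $O\big((h/s+sG)\,t/\epsilon\big)$.*

*Proof.* The resets at any one depth have total weight at most $t/\epsilon$. The major depths therefore contribute at most $(h/s+1)t/\epsilon$.

A *window* of a leader is a maximal period during which it is a leader with a fixed stamp. Its generation is constant during a window, and each portion of mass enters at most one window of each generation. A reset at a node $v$ that is already a leader closes a window of mass $\epsilon w(v)$. Such resets contribute at most $t/\epsilon$ per generation.

The remaining resets turn minor nodes into leaders. During a window of a leader $r$, the nodes that become next-generation leaders below $r$ are promoted in the sense of Lemma 2.1, applied to the mass of that window with $a=2\epsilon$. They contribute at most $st/(2\epsilon)$ per generation. ∎

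### 3.2 Bets

Write $P_j$ and $g_j$ for the pending imbalance and generation of clock $j$. Let $A\ge50$ be an integer constant, to be fixed in Lemma 3.4. For $0\le j<K$ put

$$
Z_j=P_j-P_{j+1},\qquad \beta_j=2^{-\min\{j,\,K-j\}/16},\qquad c_j=A\beta_j,\qquad G_j=200A/\epsilon_j .
$$

Then $\sum_j\beta_j\le48$, $\beta_j\ge\epsilon_j^{1/16}$, and $\beta_j\ge h_j^{-1/16}$.

The terms $\rho_t$ in (3.1) cancel in $Z_j$. So $Z_j$ changes only when clock $j$ or $j+1$ resets, and only below the node that resets.

Call a node a *$j$-mark* if it is a leader of clock $j$ or of clock $j+1$. Let $\bar Z_j$ be $Z_j$ stopped at the condition $|Z_j|\ge c_j$. For fixed $j$ and $v$, let $z_i$ be the value of $\bar Z_j$ at the $i$-th $j$-mark on the path to $v$, or at $v$ itself if there are fewer than $i$ marks. Thus $z_1=0$. For $1\le i\le G_j$ define the bet

$$
B_{j,i}(v)=\frac{2}{c_j^2}\,z_i\,(z_{i+1}-z_i).
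$$

One more bet handles imbalance that the slowest clock has already registered. Let $Y=\rho_t-t-P_0$. By (3.1), $Y$ changes only when clock $0$ resets, and only below the node that resets. Let $\bar Y$ be $Y$ stopped at the condition "$Y\ge A^2$ or $g_0>50A$", and put $B_*=\bar Y/A^2$.

**Lemma 3.3 (Bounded Bets).** *Every bet is balanced, vanishes at the root, and vanishes identically at time $0$. Moreover,*

$$
|z_{i+1}-z_i|\le12\epsilon_j,\qquad |B_{j,i}|\le48\epsilon_j/c_j,\qquad -417/A\le B_*\le20 .
$$

*Proof.* Let $v'$ be a child of $v$. If the path to $v$ has exactly $i$ marks, then

$$B_{j,i}(v')-B_{j,i}(v)=\frac{2z_i}{c_j^2}\big(\bar Z_j(v')-\bar Z_j(v)\big),$$

with the same $z_i$ for both children. Otherwise the difference is zero. So $B_{j,i}$ is balanced. The function $B_*$ is a stopped balanced function, and the vanishing claims are immediate.

By Lemma 3.1(1), $Z_j$ moves by at most $8\epsilon_j+8\epsilon_{j+1}=12\epsilon_j$ along any stretch of a path with no mark in its interior. This bounds $|z_{i+1}-z_i|$. It also gives $|\bar Z_j|\le c_j+12\epsilon_j\le2c_j$, and hence the bound on $B_{j,i}$.

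At every node up to and including the one where $Y$ stops, $g_0\le50A+1$. Lemma 3.1(2) gives $-1\le P_0\le416A$ there, so $Y\ge-417A$. If such a node $v$ has a parent $u$, then $Y(u)<A^2$ and

$$
Y(v)\le\rho_t(v)+1\le2\rho_t(u)+1\le2(A^2+1+416A)+1\le20A^2 .\qquad∎
$$

**Lemma 3.4 (Detection).** *Let $S=B_*+\sum_{j,i}B_{j,i}$ and $\Lambda=2A^2$. If $A$ is a sufficiently large absolute constant, then at all times $S(v)\ge-1/20$ for every $v$, and $S(v)\ge19/20$ whenever $\rho_t(v)\ge\Lambda$.*

*Proof.* Say that *pair $j$ fires* at $v$ if $|z_{G_j+1}|\ge c_j$. We have

$$
\sum_{i=1}^{G_j}B_{j,i}(v)=\frac{z_{G_j+1}^2-\sum_{i}(z_{i+1}-z_i)^2}{c_j^2}
\ \ge\ \mathbf 1[\text{pair $j$ fires}]-\frac{144\,G_j\epsilon_j^2}{c_j^2}.
$$

The last term is at most $28800\cdot2^{-7j/8}/A$. Choose $A$ so that these terms and $417/A$ sum to at most $1/20$. This proves the first claim.

For the second claim, suppose $\rho_t(v)\ge\Lambda$. It suffices to show that some pair fires at $v$ or that $B_*(v)\ge1$. Call a node *quiet* if $|Z_j|<c_j$ there for all $j$. The root is quiet. Lemma 3.1(1) gives $|P_K|\le8$, so at a quiet node, for every $j$,

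$$
P_j\le8+\sum_{j'}c_{j'}\le49A,\qquad\text{and hence}\qquad g_j\le50A/\epsilon_j . \tag{3.2}
$$

Suppose the path to $v$ has a node that is not quiet. Let $u$ be the first, and take $j$ with $|Z_j(u)|\ge c_j$. By (3.2) at the parent of $u$, at most $1+150A/\epsilon_j\le G_j$ $j$-marks lie above $u$. So $z_{G_j+1}$ is read at $u$ or below it, and it equals $Z_j(u)$. Pair $j$ fires.

Otherwise the whole path is quiet, and $g_0\le50A$ along it. Also $Y(v)\ge2A^2-1-49A\ge A^2$. So $Y$ stops on this path at a value of at least $A^2$, and $B_*(v)\ge1$. ∎

From now on $A$ and $\Lambda$ are fixed. Let $\operatorname{price}_t(B)$ be the total price of the changes to a bet $B$ up to time $t$.

**Lemma 3.5 (Price of the Bets).** *We have $\operatorname{price}_t(B_*)=O(\sqrt h\,t)$ and, for every $j<K$,*

$$
\sum_{i=1}^{G_j}\operatorname{price}_t(B_{j,i})=O\big(\sqrt{h_j}\,G_j\,t/\epsilon_j\big).
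$$

*Proof.* Treat simultaneous resets of different clocks one after another. A reset at $v$ changes bets only below $v$. Indeed, the value of a bet at $v$ does not depend on whether $v$ itself is a mark or a stopping node.

A reset of clock $0$ of generation greater than $50A+1$ lies below a stopping node of $Y$, so it does not affect $B_*$. Lemma 3.2 now gives the first bound.

Consider a reset of clock $j$ or $j+1$ at $v$, and let $i_0$ be the number of $j$-marks above $v$.

- For $i<i_0$, the bet $B_{j,i}$ does not change.
- For $i=i_0$, its change is confined to $\{v\}$.
- For $i>i_0$, it vanishes in the subtree of $v$ except below $i$-th marks. Its change is confined to the old and new $i$-th marks in that subtree.

By Lemma 3.1(3), the marks in the subtree have weight at most $4w(v)$, both before and after the reset. The prices therefore sum over $i$ to at most $9w(v)$. They are all zero if the generation of the reset exceeds $G_j$, because $i_0$ is at least that generation. Apply Lemma 3.2 to both clocks with $G=G_j$, and note that $h/s_j+s_jG_j=O(\sqrt{h_j}\,G_j)$. ∎

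### 3.3 The Allocation Bound

**Theorem 3.6 (Biased Allocation).** *There are absolute constants $\Lambda\ge2$, $\delta_0\in(0,1/100)$, and $h_0$ with the following property. Let $h\ge h_0$ be a power of two and put $\delta=\delta_0/\sqrt h$. While mass at most $1$ is poured into a tree of height at most $h$, a randomized online rule maintains a balanced function $\phi_t$ with values in $[3/4,5/4]$, with $\phi_t(\mathrm{root})=1$ and $\phi_0\equiv1$. For every fixed pouring, time $t$, and node $v$:*

1. *$\mathbb E[1/\phi_t(v)]\le1+\delta$;*
2. *$\mathbb E[1/\phi_t(v)]\le1-5\delta$ if $\rho_t(v)\ge\Lambda$;*
3. *the changes to $\phi$ up to time $t$ have expected total price $O(\sqrt h\,t)$.*

*Proof.* Give the bets $B_*$ and $B_{j,i}$ the probabilities

$$
p_*=h^{-1/2},\qquad p_{j,i}=h^{-1/2}h_j^{1/4}/G_j .
$$

Their sum is $O(h^{-1/4})$, which is at most $1$ for $h\ge h_0$. At time $0$ choose one bet $B$ with its probability $p$, and let $\psi=h^{-1/2}B/p$ at all times. With the remaining probability let $\psi=0$. Then $\mathbb E[\psi(v)]=h^{-1/2}S(v)$.

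If $B_*$ is chosen, then $|\psi|\le20$. If $B_{j,i}$ is chosen, Lemma 3.3 gives

$$
|\psi|\le h_j^{-1/4}\,G_j\cdot48\epsilon_j/c_j\le9600\,h_j^{-3/16}.
$$

Therefore

$$
\mathbb E[\psi(v)^2]=O\Big(h^{-1/2}\big(1+\textstyle\sum_jh_j^{1/4}h_j^{-3/8}\big)\Big)=O(h^{-1/2}).
$$

Fix an absolute constant $C_1\ge1$ with $|\psi|\le C_1$ and $\mathbb E[\psi(v)^2]\le C_1h^{-1/2}$. Put $\xi=1/(40C_1)$ and $\phi=1+\xi\psi$. Since $1/(1+x)\le1-x+2x^2$ for $|x|\le1/2$,

$$
\mathbb E[1/\phi_t(v)]\le1-\xi h^{-1/2}\big(S(v)-\tfrac1{20}\big).
$$

Lemma 3.4 gives (1) and (2) with $\delta_0=\xi/10$.

Finally, by Lemma 3.5 and $1/\epsilon_j=h/h_j$, the expected price is

$$
O(t)+\sum_jO\big(h^{-1/2}h_j^{3/4}\,t/\epsilon_j\big)=O\Big(t+\sqrt h\,t\sum_jh_j^{-1/4}\Big)=O(\sqrt h\,t).\qquad∎
$$

## 4 The Upper Bound

We now turn biased allocation into a list-labeling algorithm. The algorithm is a recursion of blocks. We first bound the moves that a block makes itself, and then combine the blocks by induction.

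### 4.1 Blocks

Enlarge $h_0$ so that it is a power of four and at least $16$. A *block* owns an interval of the key order, a segment of the array, and a *horizon* $h\in\{h_0,4h_0,16h_0,\dots\}$. Its *state* is $(m,f)$, where $m$ is its number of keys and $m+f$ is the length of its segment. Put

$$
\delta=\delta_h=\delta_0/\sqrt h,\qquad \kappa=\delta/(20\Lambda).
$$

A block works in consecutive *phases*. Below, $(m,f)$ is its state at the start of the current phase.

**Short phases.** If $\kappa\min\{m,f\}<2$, the block packs its keys at the left of its segment, and the phase lasts for one insertion. The block then starts a new phase, laying out all of its keys again.

**Starting a long phase.** Otherwise the phase lasts for $\tau$ insertions, where $\tau$ is the largest power of two not exceeding $\kappa\min\{m,f\}$. Build a complete binary tree of height $D=\min\{h,\log_2\tau\}$. Divide the key interval among its leaves so that the first $i$ leaves hold $\lfloor im2^{-D}\rfloor$ keys. A node $v$ then starts with $m_v\le mw(v)+1$ keys. These key intervals stay fixed during the phase.

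Each insertion pours mass $1/\tau$ into its leaf. Run Theorem 3.6 on this pouring with fresh coins, and give each node $v$ a segment of length

$$
m_v+f\,w(v)\,\phi_t(v). \tag{4.1}
$$

The root has the block's segment. Since $\phi_t$ is balanced, the segments of two siblings partition that of their parent, from left to right.

Call a node *crowded* if its load is at least $2\Lambda$, or if its depth is divisible by $\sqrt h$ and its load is at least $\Lambda$. The root is never crowded. The *frontier* consists of the topmost crowded nodes, together with the leaves whose paths contain no crowded node. The frontier nodes partition the keys and the segment, and they are managed as follows.

- A crowded frontier node is a child block with horizon $\max\{h/4,h_0\}$.
- If $D=h$, an uncrowded frontier leaf is a child block with horizon $4h$.
- If $D<h$, an uncrowded frontier leaf is *plain*: it repacks all of its keys at each insertion.

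**Inserting.** Pass the key to its frontier node, which inserts it. Then pour the mass of the insertion, and update $\phi$ and the frontier. *Restart* every frontier node whose segment has changed or which has just become crowded. After $\tau$ insertions, start a new phase.

Restarting a node discards the blocks inside it and lays out its current keys as a new block or plain leaf. All final positions are computed first, so a layout moves each key at most once, however deep the recursion is.

### 4.2 The Cost of One Phase

**Lemma 4.1 (Child State).** *During a long phase, let $v$ be a frontier node or a node above one. Let $m'$ be its current number of keys and $f'$ the free space in its segment. Then*

$$
m'\le\tfrac54mw(v),\qquad 1\le f'\le\tfrac54fw(v),\qquad \frac{m'}{f'}\le\frac{1+\delta}{\phi_t(v)}\cdot\frac mf .
$$

*Proof.* Either $v$ is the root or its parent is uncrowded. So its load is below $4\Lambda$, and it has received at most $4\Lambda\tau w(v)$ insertions in the phase. Since $\tau w(v)\ge1$,

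$$
m'\le mw(v)+5\Lambda\tau w(v)\le(1+\delta/4)\,mw(v).
$$

By (4.1) and $\phi_t\ge3/4$,

$$
fw(v)\phi_t(v)\ \ge\ f'\ \ge\ fw(v)\big(\phi_t(v)-\delta/5\big)\ \ge\ (1-\delta/3)\,fw(v)\phi_t(v).
$$

The claims follow from $(1+\delta/4)/(1-\delta/3)\le1+\delta$ and $fw(v)\ge1/\kappa$. ∎

In particular every frontier node has room for its next insertion, so the algorithm is correct for every outcome of the coins.

The *own cost* of a phase counts its restarts, its insertions into plain leaves, and the layout that begins the next phase. It excludes the moves that child blocks make while inserting.

**Lemma 4.2 (Own Cost).** *The first $k$ insertions of a phase have expected own cost at most $C_2\,kh\,(1+m/f)$, for an absolute constant $C_2$.*

*Proof.* A short phase costs at most $m+1$. Here $m=\min\{m,f\}\cdot\max\{1,m/f\}=O(\sqrt h)(1+m/f)$, which suffices.

In a long phase, put $t=k/\tau$. By Lemma 4.1, restarting all frontier nodes in the subtree of a node $u$ costs at most $2mw(u)$.

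The segment of a node is determined by the values of $\phi$ on its path. So a change confined to $U$ alters segments only below $U$. By Theorem 3.6(3), these restarts cost $O(m\sqrt h\,t)$ in expectation.

A node that becomes a topmost crowded node is promoted in the sense of Lemma 2.1, with $a=\Lambda$ and $s=\sqrt h$. There are at most $\sqrt h$ positive major depths, so these nodes have total weight $O(\sqrt h\,t)$. Their restarts also cost $O(m\sqrt h\,t)$.

A plain leaf has weight $1/\tau$, so the insertions into plain leaves cost $O(mt)$. The next layout costs $O(m)$ and occurs only when $t=1$.

The total is $O(k\sqrt h\,m/\tau)$, and $m/\tau\le(2/\kappa)\max\{1,m/f\}=O(\sqrt h)(1+m/f)$. ∎

### 4.3 The Amortized Bound

**Lemma 4.3 (Block Cost).** *There is an absolute constant $C$ with the following property. Let $L\ge0$, and let a new block with horizon $h$ receive a fixed sequence of insertions. Suppose its state $(m_i,f_i)$ before the $i$-th insertion satisfies $f_i\ge1$ and $\min\{m_i,f_i\}\le2^L$, for every $i$. Then the expected number of moves after its initial layout is at most*

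$$
C\Big(L+\frac h{12}\Big)\sum_i\Big(1+e^{4\delta_h}\frac{m_i}{f_i}\Big).
$$

*Proof.* Put $C=2h_0C_2$ and use induction on $\lfloor2L\rfloor$. The ratio $m_i/f_i$ increases with $i$. It therefore suffices to charge each insertion, in expectation, at most $C(L+h/12)(1+e^{4\delta}m/f)$, where $(m,f)$ is the state at the start of its phase.

The phases, loads, and frontiers of the block depend only on its input. Now condition on the bets that this block chooses. Each child block, from one restart to the next, then has a fixed segment and receives a fixed sequence of insertions. Its own coins are independent of these.

Consider a child at a node $v$ of depth $d\ge1$, with horizon $h'$. By Lemma 4.1 its states satisfy

$$\min\{m',f'\}\le\tfrac54\,2^{L-d}\le2^{L'},\qquad L'=L-d/2 .$$

It holds at least one key and has $f'\ge1$, so $L'\ge0$ and the induction hypothesis applies. The hypothesis charges an insertion passed to $v$ at time $t$ at most

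$$
C\Big(L'+\frac{h'}{12}\Big)\Big(1+e^{4\delta_{h'}}\frac{1+\delta}{\phi_t(v)}\cdot\frac mf\Big). \tag{4.2}
$$

Remove the conditioning. For a given insertion, the only random quantity in (4.2) is $\phi_t(v)$. There are three cases, and the last column below comes from Theorem 3.6.

| child | depth | $\delta_{h'}$ | decrease of $L+h/12$ | $(1+\delta)\,\mathbb E[1/\phi_t(v)]$ |
|---|---|---|---|---|
| uncrowded, $h'=4h$ | $h$ | $\delta/2$ | $h/4$ | $\le e^{2\delta}$ |
| crowded, $h'=h/4$ | $\ge1$ | $2\delta$ | $\ge h/16$ | $\le e^{-4\delta}$ |
| crowded, $h'=h=h_0$ | $\ge1$ | $\delta$ | $\ge1/2$ | $\le e^{-4\delta}$ |

In each case the decrease is at least $h/(2h_0)$, and $e^{4\delta_{h'}}(1+\delta)\,\mathbb E[1/\phi_t(v)]\le e^{4\delta}$. So the expectation of (4.2) is at most

$$
C\Big(L+\frac h{12}-\frac h{2h_0}\Big)\Big(1+e^{4\delta}\frac mf\Big).
$$

This quantity is nonnegative, so it also bounds the child cost, namely zero, of an insertion in a short phase or a plain leaf. Adding the own cost $C_2h(1+m/f)$ from Lemma 4.2 completes the induction. ∎

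**Theorem 4.4 (Upper Bound).** *The bounds of Theorem 1.1 are achievable.*

*Proof.* For insertions only, use one block with horizon $h_0$ and segment $[0,M)$. Lemma 4.3 with $L=\log_2n$ bounds the expected total cost by

$$
O(\log n)\sum_{f=F+1}^{M}\frac Mf=O\Big(n\log n\cdot\log\frac{4n}{F+1}\Big).
$$

With deletions, divide the operations into rounds of $\lceil F/2\rceil$. At the start of a round with $m$ live keys, lay them out as a block with horizon $h_0$ and a segment of length $m+F\le M$. This costs $O(n/F)$ per operation of the preceding round. A deleted key remains as a placeholder until the round ends.

Before each insertion, the block has at most $2n$ keys and free space between $\max\{1,F/2\}$ and $F$. Lemma 4.3 with $L=\log_2F$ gives $O((n/F)\log 2F)$ expected moves per insertion. ∎

## 5 The Lower Bound

This section shows that a short random burst forces a constant fraction of the keys to move, from any starting layout. We first show that the burst forms clusters, and then that an algorithm cannot cheaply anticipate them.

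### 5.1 Branching Bursts

A Cauchy variable with center $z$ and scale $y$ has density $u\mapsto y/\big(\pi(y^2+(u-z)^2)\big)$. Centers and scales add under independent sums. For an integer $x$, let $p_{z,y}(x)$ be the probability that such a variable lies in $[x,x+1)$. For $y\ge1$ and $\theta=y/(y+|x-z|)$, the formulas for the density and its derivative give

$$
p_{z,y}(x),\ p_{z,y}(x+1)=\Theta(\theta^2/y),\qquad |p_{z,y}(x+1)-p_{z,y}(x)|=O(\theta^3/y^2). \tag{5.1}
$$

Let $N=2^\ell$ with $\ell\ge1$, and take a complete binary tree with $N$ leaves. Give each node of height $k$ an independent Cauchy *step* with center $0$ and scale $2^k$. The *site* of a leaf is the sum of the steps on its path, rounded down. Sites in $\{-N,\dots,N-1\}$ are *valid*. Let $k_x$ be the number of leaves with site $x$. All sums over $x$ below range over valid sites.

**Lemma 5.1 (Clustering).** *There are absolute constants $\gamma_1,\gamma_2>0$ such that, with $\lambda=\gamma_1\ell$,*

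$$
\mathbb E\sum_{x:\,k_x\ge2\lambda}k_x\ \ge\ \gamma_2N .
$$

*Proof.* Take two leaves whose lowest common ancestor has height $k\ge1$. The sum $z$ of the steps on the path to that ancestor has scale less than $2N$, so $|z|\le N$ with probability $\Omega(1)$. Given such a $z$, the two sites are independent with law $p_{z,y}$, where $y=2^k-1<N$. At least $y$ valid sites lie within distance $y+1$ of $z$, and each has probability $\Omega(1/y)$. So the two leaves share a valid site with probability $\Omega(2^{-k})$.

This probability is also $O(2^{-k})$ by (5.1). There are $N2^{k-1}$ such ordered pairs, so $\mathbb E\sum_xk_x^2=\Theta(N\ell)$.

Next take three distinct leaves. Name them so that the first two meet at height $k$ and the third joins them at height $k'>k$. Condition on all steps except the one at height $k-1$ on the path to the second leaf and the one at height $k'-1$ on the path to the third. Each of these steps affects just one of the three leaves. All three sites therefore agree with probability $O(2^{-k-k'})$. There are $O(N2^{k+k'})$ such triples. Including triples with repeated leaves, $\mathbb E\sum_xk_x^3=O(N\ell^2)$.

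Sites with $k_x<2\lambda$ contribute at most $2\lambda N$ to $\sum_xk_x^2$. For small enough $\gamma_1$, the other sites contribute $\Omega(N\ell)$ in expectation. By Cauchy–Schwarz,

$$
\mathbb E\sum_{k_x\ge2\lambda}k_x\ \ge\ \frac{\big(\mathbb E\sum_{k_x\ge2\lambda}k_x^2\big)^2}{\mathbb E\sum_xk_x^3}=\Omega(N).\qquad∎
$$

### 5.2 The Burst Bound

Suppose the array holds $m\ge2N$ *old* keys. Assign the $2N$ valid sites, in order, to gaps in the order of the old keys, with exactly $b=\lfloor m/(2N)\rfloor$ old keys between consecutive sites. A *burst of size $N$* visits the leaves from left to right. For each leaf whose site is valid, it inserts a new key in that site's gap. The burst does not depend on the layout.

**Lemma 5.2 (Burst Floor).** *There is an absolute constant $c>0$ with the following property. Suppose the array holds $m\ge2N$ keys and has $f$ free slots, where $N\le f\le cN\log_2N$. From any layout, every online algorithm makes $\Omega(m)$ expected moves during a burst of size $N$.*

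*Proof.* Fix the algorithm's coins and an index $r\in\{1,\dots,b\}$. Between each two consecutive valid sites, call the $r$-th old key a *pivot*. We show that pivots are moved $\Omega(N)$ times in expectation. Different values of $r$ give disjoint sets of pivots, so summing over $r$ proves the lemma.

*Capacities.* The pivots cut the array into one stretch for each valid site. Let $a(x)$ be the number of slots in the stretch of $x$ that are not occupied by old keys. Then $a(x)\ge0$ and $\sum_xa(x)=f$. Just after the $i$-th insertion at $x$ we have $a(x)\ge i$. Put $a(x)=0$ at invalid sites.

For each pivot, consider its slot number minus its rank among the old keys. These numbers form a nondecreasing sequence, namely the prefix sums of $a$. Suppose an insertion moves $q$ pivots. First update the entries that decrease, from left to right. Then update those that increase, from right to left. The sequence stays nondecreasing throughout. So the change in $a$ decomposes into $q$ *transfers*, each shifting capacity between two adjacent sites and leaving all capacities nonnegative.

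*The potential.* Reveal the steps in depth-first order, and serve each leaf as soon as its path is revealed. Let $\Gamma(u)=u/(u+\lambda)$, which is increasing, concave, and less than $1$ for $u\ge0$. An unserved leaf contributes

$$
\Gamma\Big(\sum_x\Pr[\text{its site is }x\mid\text{revealed steps}]\;a(x)\Big)
$$

to a potential $\Psi$. Once the leaf has been served, and the moves for its insertion have been made, its contribution is frozen. Revealing a step does not increase $\mathbb E\Psi$, by Jensen's inequality.

Initially every site has probability at most $1/N$, so $\Psi\le N\,\Gamma(f/N)\le f/\lambda$. At the end, $\Psi\ge\sum_x\sum_{i\le k_x}\Gamma(i)$. A site with $k_x\ge2\lambda$ contributes at least $k_x/4$ to this sum, so Lemma 5.1 gives $\mathbb E\Psi\ge\gamma_2N/4$. With $c=\gamma_1\gamma_2/8$, the transfers must therefore raise $\Psi$ by at least $\gamma_2N/8$ in expectation.

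*One transfer.* It remains to show that transferring any amount $\alpha>0$ between sites $x$ and $x+1$ raises $\Psi$ by $O(1)$.

The contribution of the current leaf changes by at most $1$. The later leaves form unrevealed subtrees hanging off the current path, at most one of each height. In such a subtree of height $k$, all $2^k$ leaves have the same conditional law $p_{z,y}$, with $y=2^{k+1}-1\ge2^k$. Let $u$ be their common argument of $\Gamma$, and define $\theta$ as in (5.1).

Both before and after the transfer, $a(x)+a(x+1)\ge\alpha$. So $u=\Omega(\alpha\theta^2/y)$ at both times, while $u$ changes by $O(\alpha\theta^3/y^2)$. Put $\eta=\alpha/(\lambda y)$. Since $\Gamma'(u)=\lambda/(u+\lambda)^2$, the contribution of the whole subtree changes by

$$
O\!\left(\frac{\eta\,\theta^3}{(1+\eta\theta^2)^2}\right)=O\big(\min\{\eta,\ \eta^{-1/2}\}\big).
$$

The last step uses $\theta\le1$ and $(\eta\theta^2)^{3/2}\le(1+\eta\theta^2)^2$. From each height to the next, $\eta$ falls by a factor of at least two. These bounds therefore sum to $O(1)$, whatever $\alpha$, $x$, and the centers $z$ are. ∎

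### 5.3 Repeated Bursts

**Theorem 5.3 (Lower Bound).** *No randomized algorithm improves the bounds of Theorem 1.1 by more than a constant factor.*

*Proof.* We may assume that $n$ is large. In each case we give a distribution over operation sequences that does not depend on the algorithm. By averaging, some fixed sequence is at least as costly per operation.

*Insertions and deletions.* An algorithm for slack $F$ also works with any larger slack, so we may assume that $F$ exceeds a large constant. Let $N$ be the least power of two with $cN\log_2N\ge2F$. Then $N=\Theta(F/\log F)$ and $N\le F/4$.

Insert $n-N$ keys, which leaves $F+N\le2F$ free slots. Then repeat the following $\lceil n/N\rceil$ times: issue an independent burst of size $N$, and delete the keys it inserted. There are $O(n)$ operations, and each burst costs $\Omega(n)$ by Lemma 5.2. The amortized cost is $\Omega(n/N)=\Omega((n/F)\log F)$.

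*Insertions only.* Insert $\lceil n/2\rceil$ keys. Let $R$ denote the number of insertions that remain, and put $R_0=\max\{F/8,\sqrt n\}\le n/8$. While $R\ge R_0$, the array has $F+R\le9R$ free slots.

Let $N$ be the least power of two with $cN\log_2N\ge9R$. Then $N=O(R/\log n)$, so Lemma 5.2 applies. A burst of size $N$ costs $\Omega(n)$ and reduces $R$ by at most an $O(1/\log n)$ fraction. We can therefore always issue

$$
\Omega\Big(\log n\cdot\log\frac{n}{2R_0}\Big)=\Omega\Big(\log n\cdot\log\frac{4n}{F+1}\Big)
$$

bursts before $R$ falls below $R_0$. Complete the $n$ insertions arbitrarily. ∎

Theorems 4.4 and 5.3 together prove Theorem 1.1.

## 6 Model Variants

We close with what the classification does and does not say about neighboring models.

### 6.1 Larger Arrays

An algorithm may ignore extra slots, so the $O(\log n)$ bound holds whenever $M\ge(1+\Omega(1))n$. Bulánek, Koucký, and Saks proved that $n$ insertions require $\Omega(n\log n)$ expected moves whenever $M\le n^{O(1)}$ [BKS13]. The randomized complexity is thus $\Theta(\log n)$ throughout this range. Polynomial space, which saves a logarithm for deterministic algorithms, saves only a constant factor for randomized ones.

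### 6.2 Merge Stacks

The labeling reduction of [WLC26] turns a deterministic merge-stack predecessor structure with write cost $E$ and read cost $\log_2n+O(1)$ into a labeling with $O(n)$ slots and at most $E$ moves. With the deterministic labeling bound, it yields a write-read product of $\Omega(n\log^3n)$.

Theorem 1.1 shows that $O(n\log n)$ expected moves suffice at linear slack. For randomized structures, an argument that uses only the number of relabelings therefore cannot give a product above $n\log^2n$, which is their bound for membership.

### 6.3 Adversaries and Costs

The bets must be hidden. An adversary who observes the layout can force $\Omega(\log^2 n)$ moves per insertion at linear space [BKS12]. Our bounds are expected and amortized, and they count moves. We have not optimized the constants or the time needed to simulate the clocks.

## References

[BCF+22] M. A. Bender, A. Conway, M. Farach-Colton, H. Komlós, W. Kuszmaul, and N. Wein. Online list labeling: Breaking the $\log^2 n$ barrier. *FOCS*, 2022.

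[BCF+24] M. A. Bender, A. Conway, M. Farach-Colton, H. Komlós, M. Koucký, W. Kuszmaul, and M. Saks. Nearly optimal list labeling. *FOCS*, 2024.

[BDF05] M. A. Bender, E. D. Demaine, and M. Farach-Colton. Cache-oblivious B-trees. *SIAM Journal on Computing*, 2005.

[BF03] G. S. Brodal and R. Fagerberg. Lower bounds for external memory dictionaries. *SODA*, 2003.

[BKS12] J. Bulánek, M. Koucký, and M. Saks. Tight lower bounds for the online labeling problem. *STOC*, 2012.

[BKS13] J. Bulánek, M. Koucký, and M. Saks. On randomized online labeling with polynomially many labels. *ICALP*, 2013.

[BS80] J. L. Bentley and J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *Journal of Algorithms*, 1980.

[CZ52] A. P. Calderón and A. Zygmund. On the existence of certain singular integrals. *Acta Mathematica*, 1952.

[Dru13] A. Drucker. High-confidence predictions under adversarial uncertainty. *ACM Transactions on Computation Theory*, 2013.

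[IKR81] A. Itai, A. G. Konheim, and M. Rodeh. A sparse table implementation of priority queues. *ICALP*, 1981.

[IP12] J. Iacono and M. Pătraşcu. Using hashing to solve the dictionary problem (in external memory). *SODA*, 2012.

[RG15] C.-H. Rhee and P. W. Glynn. Unbiased estimation with square root convergence for SDE models. *Operations Research*, 2015.

[WLC26] S. Wang, Z. Lu, and J. Chen. The price of order in the logarithmic method. arXiv:2608.06388, 2026.

[Yi09] K. Yi. Dynamic indexability: The query-update tradeoff for one-dimensional range queries. arXiv:0811.4346; conference version in *PODS*, 2009.

[Zha93] J. Zhang. *Density Control and On-Line Labeling Problems*. PhD thesis, University of Rochester, 1993.
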